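\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\title[Nonlinear interfaces driven by heavy-tailed noise]
{Stationary states and stable scaling limits of nonlinear interfaces driven by heavy-tailed noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{Step #1:}}}

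\begin{document}
\maketitle

\begin{abstract}
We consider the uniformly convex $\nabla\phi$ interface dynamics on $\Z^d$ with i.i.d.\ L\'evy processes in place of Brownian motions. A shift invariant stationary state for the gradients exists if and only if the noise has a finite moment of order $\alpha_c=(d+2)/(d+1)$. In that case there is exactly one integrable ergodic state for each tilt, and the hydrodynamic limit holds. For noise of tail index $\alpha\in(\alpha_c,2)$, the fluctuations converge to a linear heat equation driven by $\alpha$-stable white noise. For $1<\alpha\le\alpha_c$ and asymptotically linear interaction we obtain the same equation with a different diffusion matrix.

\medskip
\noindent{\it Key words and phrases:} $\nabla\phi$ model, harness, stable noise, gradient bounds, hydrodynamic limit, fluctuations.

\noindent{\it 2020 Mathematics Subject Classification.} 60K35, 60G52, 60H15, 82C24.
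\end{abstract}

\section{Introduction}
The $\nabla\phi$ model is the basic effective model of a fluctuating interface. For Brownian noise and uniformly convex potentials, its stationary states, hydrodynamic limit and Gaussian scaling limit are well understood (\cite{FS}, \cite{NS}, \cite{GOS}, \cite{AW}, \cite{CDS}, \cite{AD}). Growth models with power law noise have been studied in physics since \cite{Zh}, \cite{Kr}, where rare large kicks were found to change the scaling exponents. The rigorous results on infinite lattice systems with such noise that we know of concern linear interactions (\cite{To}), or use an on-site restoring force (\cite{XZ}), which an interface does not have.

This paper treats nonlinear interfaces driven by general L\'evy noise. The heights $\phi(t,x)\in\R$, $x\in\Z^d$, $d\ge1$, solve
\begin{equation}\label{e:sys}
d\phi(t,x)=\dv A(\nabla\phi)(t,x)\,dt+dZ_x(t),
\end{equation}
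where the $Z_x$ are i.i.d.\ L\'evy processes and $A$ satisfies Assumption \ref{a:main}. We have two reasons for studying \eqref{e:sys}.

The first is the tail problem for harnesses: how heavy can the noise be before the interface loses its local equilibrium? Harnesses were introduced by Hammersley \cite{Ha}. For \emph{linear} harnesses in discrete time with symmetric noise, Toom \cite{To} showed that the differences of order $n$ of the height converge if the noise has a moment of order greater than $(d+2)/(d+n)$, and diverge if some smaller moment is infinite. The exceptions are the heights in $d\le2$, which always diverge. There the height is a sum of independent variables, and we know of no corresponding result for a nonlinear interaction. We settle the nonlinear problem for \eqref{e:sys}, for the heights ($n=0$) and the slopes ($n=1$), by necessary and sufficient conditions which also decide the borderline cases.

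The second is to find out what remains of the theorems of Funaki--Spohn \cite{FS}, Naddaf--Spencer \cite{NS} and Giacomin--Olla--Spohn \cite{GOS} when the noise has infinite variance. Their proofs rest on reversibility with respect to a Gibbs measure. The approach of \cite{CDS} needs no Gibbs measure, but it starts from a stationary solution of finite energy. Neither is available here. We show that the classification of stationary states and the hydrodynamic limit hold under the optimal moment condition, and that the scaling limits are stable. To our knowledge none of this was known for nonlinear $A$ and noise of infinite variance.

The exponent $\alpha_c$ has a simple origin. A kick of size $z$ which has spread to distance $R$ produces slopes of order $zR^{-d-1}$, and these remain of order one on a space-time volume $z^{(d+2)/(d+1)}$. To make this rigorous we use bounds on the propagation of a disturbance which do not involve the additive noise, together with integration by parts in the stochastic convolution. Both devices were used for stable lattice systems in \cite{XZ}. We pass from energy estimates to annealed gradient bounds by shift invariance, as in \cite{DD}. Comparing solutions driven by the same noise goes back to \cite{FS}, and subtracting a reference solution to obtain a homogenization problem appears in \cite{CDS}. The commutation of linearization and homogenization is known in other settings (\cite{AFK}, \cite{AW}, \cite{AD}). Applying a concentration inequality to the error of a linear approximation is in the spirit of \cite{DGO}.

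Here are two examples. If $A_i=V'$ with $V$ even and $Z=\sqrt2B$, then \eqref{e:sys} is the model of \cite{FS}. Next let $d=2$, $A_i(r)=r+\arctan r$, and let $Z$ be symmetric $\alpha$-stable. Stationary states exist exactly for $\alpha>4/3$. The diffusion matrix of the fluctuations is strictly larger than the identity, as a quadratic form, for $4/3<\alpha<2$ (see \eqref{e:DA}), and equals the identity for $1<\alpha\le4/3$.

Section 2 contains the assumptions, the main results and the basic estimates. Sections 3, 4 and 5 deal with stationary states, the hydrodynamic limit and fluctuations, respectively. A compactness lemma is proved in the appendix.

\section{Notation, assumptions, main results and basic estimates}
\subsection{Notation, assumptions and main results}
We write
$$\nabla_i\phi(x)=\phi(x+e_i)-\phi(x),\qquad \dv F(x)=\sum_{i=1}^d\big(F_i(x)-F_i(x-e_i)\big),$$
and $A(\eta)=(A_i(\eta_i))_{i\le d}$. For functions on $\R^d$ the symbols $\nabla$ and $\dv$ have their usual meaning. The following is assumed throughout.

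\begin{assumption}\label{a:main}\
\begin{enumerate}
\item $A_i\in C^1(\R)$ and $0<c_-\le A_i'\le c_+<\infty$.
\item The $Z_x$ are independent copies of a non-deterministic L\'evy process $(Z(t))_{t\in\R}$ with L\'evy measure $\nu$ and a finite moment of some positive order. If $\E|Z(1)|<\infty$, we normalize $\E Z(1)=0$.
\end{enumerate}
\end{assumption}

For $q>0$, the quantities $\E|Z(1)|^q$, $\E\sup_{[0,1]}|Z|^q$ and $\int_{|z|>1}|z|^q\nu(dz)$ are finite or infinite together (\cite{Sa}, Section 25). Let $\mathbb B$ be the space of functions on $\Z^d$ of at most polynomial growth. By Borel--Cantelli, $x\mapsto\sup_{|t|\le T}|Z_x(t)|$ lies in $\mathbb B$ a.s. The integral equation for $\phi-Z$ is globally Lipschitz in every polynomially weighted supremum norm. Hence \eqref{e:sys} has a unique pathwise solution in $\mathbb B$ for each initial datum in $\mathbb B$. Random initial data are taken independent of the future noise.

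The gradient $\eta=\nabla\phi$ is a Markov process, the unique solution of
\begin{equation}\label{e:grad}
d\eta=\nabla\dv A(\eta)\,dt+d\nabla Z.
\end{equation}
A \emph{stationary state} is a probability measure on $\nabla\mathbb B$ which is invariant under \eqref{e:grad} and under the shifts of $\Z^d$. A shift invariant measure $\mu$ is \emph{integrable} if $\int|\eta(0)|d\mu<\infty$, and then its \emph{tilt} is $\int\eta(0)d\mu\in\R^d$. We also use the following notation.
\begin{itemize}
\item $\alpha_c=(d+2)/(d+1)$. The positive constants $C,c$ may change from line to line.
\item $Q_R=[R^2,4R^2]\times\{x\in\Z^d:|x|\le R\}$, and $\fint$ denotes an average.
\item For $k=(n,y)\in\Z\times\Z^d$, the \emph{block} $\zeta_k$ is the path $s\mapsto Z_y(n+s)-Z_y(n)$, $s\in[0,1]$. The blocks are i.i.d., and $\|\zeta_k\|$ is the supremum norm.
\item $\Omega$ is the space of noise increments and $\tau_{t,x}$ are its shifts. A random variable $Y$ on $\Omega$ is identified with the field $Y(t,x)=Y\circ\tau_{t,x}$.
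\item For any field $Y$ on $\R\times\Z^d$, put $[Y]_N(t,x)=Y(N^2t,\lfloor Nx\rfloor)$, $x\in\R^d$.
\end{itemize}

\begin{thm}\label{t:stat}\
\begin{enumerate}
\item Let $\E|Z(1)|^{\alpha_c}<\infty$. For each $u\in\R^d$ there is exactly one integrable, shift ergodic stationary state $\mu_u$ with tilt $u$. It is the law of $\eta^u(0,\cdot)$ for a solution $\eta^u(t,x)=\eta^u\circ\tau_{t,x}$ of \eqref{e:grad} which depends only on the past noise. If the law of $\nabla\phi(0,\cdot)$ is integrable and shift ergodic with tilt $u$, then
$$\lim_{T\to\infty}\fint_0^T\E|\nabla\phi(t,0)-\eta^u(t,0)|\,dt=0.$$
\item If $\E|Z(1)|^{\alpha_c}=\infty$, there is no stationary state, integrable or not.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:height}
Let $\phi(0,x)=u\cdot x$. The family $(\phi(t,0))_{t\ge0}$ is tight after some deterministic centering if and only if $d\ge3$ and $\E|Z(1)|^{1+2/d}<\infty$. In that case $\sup_t\E|\phi(t,0)|<\infty$.
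\end{thm}

From now on $h_0$ is a Lipschitz function on $\R^d$, and $\phi_N$ is the solution with $\phi_N(0,x)=Nh_0(x/N)$.

\begin{thm}\label{t:hydro}
Let $\E|Z(1)|^{\alpha_c}<\infty$. The flux $\bar A(u)=\E A(\eta^u)$ is $C^1$, and $D\bar A$ is bounded and uniformly elliptic. The equation
\begin{equation}\label{e:pde}
\p_th=\dv\bar A(\nabla h)\quad\text{in }(0,\infty)\times\R^d
\end{equation}
has a unique weak solution with $\nabla h\in L^2_\loc$ and $|h(t,x)-h_0(x)|\le C\sqrt t$. For each compact $D\subset[0,\infty)\times\R^d$,
$$\lim_{N\to\infty}\E\int_D\big|N^{-1}[\phi_N]_N-h\big|=0.$$
\end{thm}

For the fluctuations we assume that, for some $\alpha\in(1,2)$ and $p_\pm\ge0$ with $p_++p_->0$,
\begin{equation}\label{e:tail}
r^\alpha\nu((r,\infty))\to p_+,\qquad r^\alpha\nu((-\infty,-r))\to p_-\qquad(r\to\infty).
\end{equation}
Let $\nu_\alpha$ be the measure with tails exactly $p_\pm r^{-\alpha}$, and $\Psi_\alpha(\theta)=\int(1+i\theta z-e^{i\theta z})\nu_\alpha(dz)$. The stable white noise $\Lambda$ on $(0,\infty)\times\R^d$ is defined by
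$$\E\exp\Big(i\int g\,d\Lambda\Big)=\exp\Big(-\int\Psi_\alpha(g)\Big),\qquad g\in L^\alpha.$$
Put $\chi=(d+2)/\alpha-d$, so that $\chi<1$ exactly when $\alpha>\alpha_c$. For $\alpha\le\alpha_c$ we shall also require
\begin{equation}\label{e:kappa}
A_i'(r)\to\kappa_i\quad\text{as }|r|\to\infty,\qquad\kappa:=\diag(\kappa_1,\dots,\kappa_d).
\end{equation}
Given a bounded, measurable, uniformly elliptic matrix field $\bar a$, let $\Gamma(t,x;s,y)$ be the fundamental solution of $\p_t=\dv(\bar a\nabla)$. By \cite{Ar}, $\Gamma$ has Gaussian upper bounds, is continuous for $s<t$, and represents every weak solution in $L^\infty_tL^2_x\cap L^2_tH^1_x$.

\begin{thm}\label{t:fluct}
Assume \eqref{e:tail}. If $\alpha>\alpha_c$, let $\bar a=D\bar A(\nabla h)$. If $\alpha\le\alpha_c$, assume \eqref{e:kappa} and let $\bar a=\kappa$. Then, jointly in law for finitely many $t>0$ and $f\in C_c^\infty(\R^d)$,
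$$N^{-\chi}\int[\phi_N-\E\phi_N]_N(t,x)f(x)\,dx\ \Longrightarrow\ \int_0^t\!\!\int g_{t,f}\,d\Lambda,$$
where $g_{t,f}(s,y)=\int f(x)\Gamma(t,x;s,y)\,dx$. That is, the limit is the solution of $\p_tX=\dv(\bar a\nabla X)+\Lambda$ with $X(0)=0$.
\end{thm}

\begin{thm}\label{t:eq}
Assume \eqref{e:tail} with $\alpha>\alpha_c$, let $\eta$ have law $\mu_u$, and let $\bar a=D\bar A(u)$. For $f\in C_c^\infty(\R^d;\R^d)$,
$$N^{1-\chi}\int\big(\eta(\lfloor Nx\rfloor)-u\big)\cdot f(x)\,dx\ \Longrightarrow\ \int_0^\infty\!\!\int g\,d\Lambda,$$
where $g(s,y)=-\int\dv f(x)\,\Gamma(s,x;0,y)\,dx$.
\end{thm}

\begin{rem}
In the second case of Theorem \ref{t:fluct} the fluctuations are at least of order $N$. So the moment exponent in Theorem \ref{t:hydro} cannot be lowered. We make no claim about fluctuations for $\alpha\le1$, or for $\alpha\le\alpha_c$ without \eqref{e:kappa}.
\end{rem}

\subsection{Basic estimates}
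\subsubsection{Propagation of a disturbance}
Let $\phi,\phi'$ be two solutions. On a time interval where their noises have the same increments, $w=\phi'-\phi$ solves
\begin{equation}\label{e:lin}
\p_tw=\dv(a\nabla w),\qquad a=\diag(a_i(t,x)),\quad c_-\le a_i\le c_+,
\end{equation}
with $a_i=\int_0^1A_i'(\nabla_i\phi+r\nabla_iw)\,dr$. Let $P_{t,s}$ be the solution operator of \eqref{e:lin}. Its kernel $p(t,x;s,y)$ is nonnegative and sums to one in $x$ and in $y$. We use the Nash--Aronson bounds (\cite{GOS}, Propositions B.3 and B.4):
\begin{align}
p(t,x;s,y)&\le C(1+t-s)^{-d/2}\exp\big(-c|x-y|/\sqrt{1+t-s}\big),\label{e:up}\\
p(t,x;s,y)&\ge c(t-s)^{-d/2}\qquad\text{if }1\vee|x-y|^2\le t-s.\label{e:low}
\end{align}
The constants depend only on $d$ and $c_\pm$, so the bounds extend by approximation from continuous to measurable $a$.

Fix a sufficiently small $c_0>0$. We call $w$ a \emph{pulse of size $m$} at $(0,0)$ if it solves an equation \eqref{e:lin} for $t\ge1$ and
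\begin{equation}\label{e:pulse}
|w(t,x)|\le m(1+t)^{-d/2}\exp\big(-c_0|x|/\sqrt{1+t}\big),\qquad t\ge0.
\end{equation}
Pulses at other points are defined by translation. The \emph{response} to a change of the noise is the resulting change of the solution. The response to an additional jump $z$ at $(s,y)$ is $zp(\cdot,\cdot\,;s,y)$, with $a$ depending on the jump. It is a pulse of size $C|z|$.

\begin{lem}\label{l:pulse}\
\begin{enumerate}
\item The response $w$ to replacing $\zeta_k$ by $\zeta_k+\vartheta$, $k=(n,y)$, is a pulse of size $C\|\vartheta\|$ at $k$. Moreover $\sum_xw(t,x)=\vartheta(1)$ for $t\ge n+1$.
\item For a pulse of size $m$ at $(0,0)$ and $R\ge1$,
$$\int_{R^2}^{4R^2}\sum_xe^{c|x|/R}|\nabla w|^2\,dt\le Cm^2R^{-d},\qquad\int_{R^2}^{4R^2}\sum_x|\nabla w|\,dt\le CmR.$$
\item If $w$ solves \eqref{e:lin} in $\mathbb B$ for $t\ge0$, and $R\ge1$, then
$$\Big(\fint_{Q_R}|\nabla w|^2\Big)^{1/2}\le CR^{-d-1}\sum_ye^{-c|y|/R}|w(0,y)-w(0,0)|.$$
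\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $k=(0,0)$. On $[0,1]$ the function $w-\vartheta(t)\delta_0$ solves \eqref{e:lin} with the source $\vartheta(t)\dv(a\nabla\delta_0)$. Hence
\begin{equation}\label{e:ibp}
w(t)=\vartheta(t\wedge1)P_{t,t\wedge1}\delta_0+\int_0^{t\wedge1}\vartheta(s)P_{t,s}\dv(a(s)\nabla\delta_0)\,ds.
\end{equation}
The function $\dv(a\nabla\delta_0)$ is bounded, is supported in $|x|\le1$, and has sum zero. Now apply \eqref{e:up}.

(2) Let $\theta(x)=e^{c|x|/R}$ with $c\le c_0/2$, so that $|\nabla\theta|\le C\theta/R$. Summation by parts and Young's inequality give
$$\frac d{dt}\sum_x\theta w^2\le-c_-\sum_x\theta|\nabla w|^2+CR^{-2}\sum_x\theta w^2.$$
By \eqref{e:pulse}, $\sum_x\theta w^2\le Cm^2R^{-d}$ on $[R^2,4R^2]$. Integration gives the first bound. The second follows by Cauchy--Schwarz, since $\sum_x\theta^{-1}\le CR^d$.

(3) Write $\nabla w(t,x)=\sum_y\nabla p(t,x;0,y)(w(0,y)-w(0,0))$. Use Minkowski's inequality and apply (2) to each $p(\cdot,\cdot\,;0,y)$.
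\end{proof}

\subsubsection{Resampling a block and inserting a jump}
Let $\Phi(r)=\sqrt{1+r^2}-1$. It is even and convex, and $c\min(|r|,r^2)\le\Phi(r)\le\min(|r|,r^2)$. The next lemma is a variant of the inequalities of \cite{BE} and \cite{ES}.

\begin{lem}\label{l:ES}
Let $F$ be an integrable function of countably many independent variables, and let $F^{(k)}$ be obtained by resampling the $k$th one. Then
$$\Phi(\E|F-\E F|)\le\E\Phi(F-\E F)\le C\sum_k\E\Phi(F^{(k)}-F).$$
\end{lem}
\begin{proof}
The first inequality is Jensen's. Since $|\Phi'|\le1$ and $0\le\Phi''\le1$, we have $\Phi(r+s)\le\Phi(r)+\Phi'(r)s+C\Phi(s)$. Enumerate the variables, and let $\mathcal F_k$ be generated by the first $k$. Apply this inequality successively to the martingale differences $\E[F-F^{(k)}\,|\,\mathcal F_k]$. The linear terms have mean zero. Conclude by Jensen's inequality and $L^1$ martingale convergence.
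\end{proof}

The jumps $(s,y,z)$ of the noise form a Poisson process $\Pi$ with intensity $\pi=ds\otimes(\text{counting measure})\otimes\nu$.

\begin{lem}\label{l:ins}
Let $S$ be a bounded set on which $|z|\ge1$, with $\pi(S)>0$. Adding one independent jump with law $\pi(\cdot\cap S)/\pi(S)$ changes the law of the noise by at most $\pi(S)^{-1/2}$ in total variation.
\end{lem}
\begin{proof}
The new law has density $\Pi(S)/\pi(S)$, whose variance is $1/\pi(S)$.
\end{proof}

\section{Existence and non-existence of stationary states}
\subsection{Flat initial data}
Let $\E|Z(1)|<\infty$. Comparing a solution with the noiseless one, as in \eqref{e:ibp}, shows that $\E|\phi(t,x)|$ is finite and locally bounded in $t$ for deterministic initial data.

Now let $\phi(0,x)=u\cdot x$. The field $\phi(t,x)-u\cdot x$ is shift covariant, so it has mean zero by \eqref{e:sys}. Let $w_n$ be the response to resampling the block $(n,0)$. It is a pulse whose size has the law of $m:=C\|\zeta-\zeta'\|$, where $\zeta,\zeta'$ are independent blocks. Let $L$ be a convolution operator with finitely supported kernel, and $F=L\phi(t,0)$. By shift invariance, summing over the site of the block in Lemma \ref{l:ES} amounts to summing over the point of observation. Thus
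\begin{equation}\label{e:MT}
\E\Phi(F-\E F)\le C\sum_{0\le n<t}\E\sum_x\Phi\big(Lw_n(t,x)\big).
\end{equation}
For $L$ a multiple of the identity, \eqref{e:pulse} gives, for all $N\ge1$,
\begin{equation}\label{e:MT0}
\E\Phi\big(\phi(t,0)/N\big)\le C\sum_{1\le j\le t+1}\E\min\big(m/N,\ m^2N^{-2}j^{-d/2}\big).
\end{equation}

\begin{prop}\label{p:flat}
Let $\E|Z(1)|^{\alpha_c}<\infty$ and $\phi(0,x)=u\cdot x$.
\begin{enumerate}
\item There is a function $\sigma(r)\le Cr$, with $\sigma(r)=o(r)$ as $r\to\infty$, such that for all $H\ge1$ and $x\in\Z^d$,
$$\fint_0^H\E|\phi(t,x)-\phi(t,0)-u\cdot x|\,dt\le\sigma(|x|).$$
\item For each $T$, $\ N^{-1}\sup_{t\le TN^2}\E|\phi(t,0)|\to0$ as $N\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
For integers $r\ge1$ put
$$J_r(m)=\sum_{R=1,2,4,\dots}\Big(1\wedge\frac Rr\Big)\min(mR,\,m^2R^{-d}).$$
Splitting the sum at $R=m^{1/(d+1)}$ gives $J_r(m)\le J_1(m)\le Cm^{\alpha_c}$. By dominated convergence, $\E J_r(m)\to0$ as $r\to\infty$.

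Let $Lw(x)=(w(x+re_i)-w(x))/r$. For $q=1,2$ we have
$$\|Lw\|_{\ell^q}\le\min\big(\|\nabla_iw\|_{\ell^q},\,2r^{-1}\|w\|_{\ell^q}\big).$$
For a pulse of size $m$ at $(0,0)$, Lemma \ref{l:pulse}(2) and \eqref{e:pulse} therefore give
$$\int_{R^2}^{4R^2}\sum_x\Phi(Lw)\,dt\le C\Big(1\wedge\frac Rr\Big)\min(mR,\,m^2R^{-d}).$$
By \eqref{e:pulse}, the bound for $R=1$ also holds on $[0,1]$. Hence $\int_0^\infty\sum_x\Phi(Lw)\,dt\le CJ_r(m)$.

Now integrate \eqref{e:MT} over $[0,H]$. At most $2H$ values of $n$ contribute, so by Jensen's inequality
$$\Phi\Big(\fint_0^H\E\Big|\frac{\phi(t,re_i)-\phi(t,0)}r-u_i\Big|\,dt\Big)\le C\,\E J_r(m).$$
Joining $0$ to $x$ by $d$ coordinate segments proves (1). For (2), group the terms of \eqref{e:MT0} with $R^2\le j<4R^2$. Their total is at most $C_T\E J_N(m)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:stat}}
\begin{proof}[Proof of (1)]
Let $\phi^{[s]}$ start from $u\cdot x$ at time $s$, and put $\eta_t=\nabla\phi^{[-t]}(0,0)$. Write $\|\cdot\|_1$ for the norm of $L^1(\PP)$.

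\step1 Convergence of $\eta_t$ in the Ces\`aro sense.

For $s\ge0$, the function $w=\phi^{[-s]}-\phi^{[0]}$ solves \eqref{e:lin} for $t\ge0$. We have $\E|\nabla w(t,x)|=\|\eta_{t+s}-\eta_t\|_1$ for every $x$. Also $w(0,\cdot)$ has the law of $x\mapsto\phi^{[0]}(s,x)-u\cdot x$. By Lemma \ref{l:pulse}(3) and Proposition \ref{p:flat}(1), for all $H,R\ge1$,
$$\fint_0^H\fint_{R^2}^{4R^2}\|\eta_{t+s}-\eta_t\|_1\,dt\,ds\le CR^{-d-1}\sum_ye^{-c|y|/R}\sigma(|y|)=:\e_R,$$
and $\e_R\to0$ as $R\to\infty$. Let $\bar\eta_H=\fint_0^H\eta_s\,ds$. Then
$$\|\bar\eta_H-\eta_t\|_1\le\frac1H\int_0^t\|\eta_s-\eta_t\|_1\,ds+\fint_0^H\|\eta_{t+s}-\eta_t\|_1\,ds.$$
Hence $\limsup_H\fint_{R^2}^{4R^2}\|\bar\eta_H-\eta_t\|_1\,dt\le\e_R$ for each $R$. It follows that $\bar\eta_H$ is Cauchy in $L^1$. Its limit $\eta^u$ has mean $u$ and satisfies $\fint_{R^2}^{4R^2}\|\eta^u-\eta_t\|_1\,dt\le\e_R$.

\step2 The stationary solution.

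We have $\nabla\phi^{[-s]}(t,x)=\eta_{s+t}\circ\tau_{t,x}$. Average the integrated form of \eqref{e:grad} for $\nabla\phi^{[-s]}$ over $s\in[R^2,4R^2]$, and let $R\to\infty$. Since $A$ is Lipschitz, the field $\eta^u(t,x)$ satisfies it too, a.s.\ for each pair of times. This field is curl free. The integrated equation provides a c\`adl\`ag version with $\E\sup_{t\in[0,1]}|\eta^u(t,0)|<\infty$, which thus has polynomial growth in $x$.

Since $\eta^u(t,\cdot)$ depends only on the noise before time $t$, its law $\mu_u$ is a stationary state. It is shift ergodic, being a factor of an i.i.d.\ field. We denote by $\phi^u$ a solution of \eqref{e:sys} with gradient $\eta^u$.

\step3 Convergence and uniqueness.

Let $\nabla\phi(0,\cdot)$ be integrable and shift ergodic with tilt $u$. By the mean ergodic theorem, $(\phi(0,re_i)-\phi(0,0))/r$ converges in $L^1$. A shift by $e_j$ changes this quotient by $(\nabla_j\phi(0,re_i)-\nabla_j\phi(0,0))/r$, which tends to zero in $L^1$. So the limit is invariant under all shifts, and equals $u_i$. Therefore
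\begin{equation}\label{e:sub}
\E|\phi(0,y)-\phi(0,0)-u\cdot y|=o(|y|).
\end{equation}
This applies to $\phi^u$ as well. Lemma \ref{l:pulse}(3) for $\phi-\phi^u$ now gives
\begin{equation}\label{e:conv}
\E\Big(\fint_{Q_R}|\nabla\phi-\eta^u|^2\Big)^{1/2}\to0\qquad(R\to\infty).
\end{equation}
By shift invariance this implies the stated convergence. If the law of $\nabla\phi(0,\cdot)$ is stationary, it must therefore be $\mu_u$.
\end{proof}

\begin{proof}[Proof of (2)]
\step1 A lower bound on the gradient of the kernel.

Let $\Sigma=\{y\in\Z^d:|y|_\infty\le\ell R\}$ and $Q_R'=[R^2,4R^2]\times\Sigma$. We claim that there are $\ell\ge1$ and $c_1>0$ such that, for all $R\ge1$ and all $a$,
\begin{equation}\label{e:PZ}
|\nabla_1p(s,y;0,0)|\ge c_1R^{-d-1}\quad\text{on a fraction at least $c_1$ of }Q_R'.
\end{equation}
Fix $s\in[R^2,4R^2]$. By \eqref{e:up}, for large $\ell$ we have $\sum_\Sigma p\ge1/2$, and $p\le CR^{-d}e^{-c\ell}$ outside $\Sigma$. Compare $p(s,y)$ with its value at the first point outside $\Sigma$ in the direction $e_1$, and sum over $y\in\Sigma$. This gives
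$$\tfrac12\le C\ell^de^{-c\ell}+3\ell R\sum_\Sigma|\nabla_1p|.$$
With $\ell$ large and fixed, we get $\fint_{Q_R'}R^{d+1}|\nabla_1p|\ge c$. Lemma \ref{l:pulse}(2) gives $\fint_{Q_R'}R^{2d+2}|\nabla_1p|^2\le C$. The Paley--Zygmund inequality proves \eqref{e:PZ}.

\step2 Insertion of a large jump.

For $r_1>r_0\ge M\ge1$, put $R_z=(|z|/M)^{1/(d+1)}$ and
\begin{equation}\label{e:S}
S_M(t,x)=\{(t-s,x-y,z):\ r_0\le|z|\le r_1,\ (s,y)\in Q'_{R_z}\}.
\end{equation}
Its intensity is at least $c\int_{r_0\le|z|\le r_1}(|z|/M)^{\alpha_c}\nu(dz)$, which tends to infinity with $r_1$.

Suppose that $\mu$ is a stationary state, and start the dynamics from it. Take $t>4R_{r_1}^2$ and insert a jump from $S=S_M(t,0)$ as in Lemma \ref{l:ins}. Given $(s,y,z)$, stationarity shows that the change of $\nabla_1\phi(t,0)$ has the law of $z\nabla_1p(s,y;0,0)$, where $zp$ is the response to a jump $z$ at $(0,0)$. This response does not depend on $(s,y)$, and given $z$ the pair $(s,y)$ is uniform on $Q'_{R_z}$. By \eqref{e:PZ}, the change has modulus at least $c_1M$ with probability at least $c_1$. Thus
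$$2\mu\big(|\eta_1(0)|\ge c_1M/2\big)\ge c_1-\pi(S)^{-1/2}.$$
Letting $r_1\to\infty$ and then $M\to\infty$ gives a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:height}}
\begin{proof}
If $d\ge3$ and the moment is finite, \eqref{e:MT0} with $N=1$ gives
$$\E\Phi(\phi(t,0))\le C\,\E\int_0^\infty\min(m,m^2s^{-d/2})\,ds=C\,\E m^{1+2/d}<\infty.$$

In the remaining cases we show the following. For each $K$ and large $t$, the noise can be modified so that its law changes by at most $1/4$ in total variation, while $\phi(t,0)$ moves by more than $K$ with probability at least $3/4$. Then every interval $I$ of length $K$ satisfies $2\PP(\phi(t,0)\in I)\le3/2$, which excludes tightness.

Let $\E|Z(1)|^{1+2/d}=\infty$. Put $R_z=(|z|/M)^{1/d}$, and insert a jump from
$$\{(t-s,y,z):\ M\le|z|\le r,\ (s,y)\in Q_{R_z}\}.$$
By \eqref{e:low} it moves $\phi(t,0)$ by at least $cM$. The intensity of this set tends to infinity with $r$, so Lemma \ref{l:ins} applies.

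Let $d\le2$. We use a perturbation of Mermin--Wagner type (cf.\ \cite{Pf}). Put $\theta(s)=\e/(s\log s)$ and $D=\{(t-s,y):2\le s\le t,\ |y|\le\sqrt s\}$. Then $\int_D\theta^2\le C\e^2$.

If $\nu\ne0$, choose a compact interval $I_0\not\ni0$ with $\nu(I_0)>0$. Add an independent Poisson process of jumps with intensity $\theta\pi$ on $D\times I_0$. The density of the new law has second moment $\exp(\nu(I_0)\int_D\theta^2)$, which is close to one for small $\e$. Add these jumps one at a time, and write $t-s_j$ for their times. They have the same sign, so by \eqref{e:low} they move $\phi(t,0)$ by at least $c\sum_js_j^{-d/2}$. This sum has bounded variance, and its mean is of order $\e\log\log t$.

If $\nu=0$, then $Z$ is a Brownian motion, and we add the drift $\theta1_D$. The Cameron--Martin density has second moment at most $e^{C\e^2}$. By Duhamel's formula and \eqref{e:low}, $\phi(t,0)$ increases by at least $c\int_2^t\theta(s)\,ds\to\infty$.
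\end{proof}

\section{Proof of the hydrodynamic limit}
In this section $\E|Z(1)|^{\alpha_c}<\infty$. The fields $\eta^u$ need not be square integrable, but their differences are, and only differences enter the energy arguments.

\subsection{The effective flux}
Let $a^u=\diag(A_i'(\eta_i^u))$. Let $\mathcal P$ be the set of pairs $(G,F)\in L^2(\Omega;\R^d)^2$ such that the field $G$ is curl free and, a.s.\ for each $s<t$,
$$G(t,x)-G(s,x)=\int_s^t\nabla\dv F(r,x)\,dr.$$
This is a closed linear subspace, hence it is weakly closed.

\begin{prop}\label{p:flux}\
\begin{enumerate}
\item $\E|\eta^u-\eta^v|^2\le C|u-v|^2$.
\item $\E[F\cdot G]=\E F\cdot\E G$ for $(G,F)\in\mathcal P$.
\item For $u,\xi\in\R^d$ there is a unique $\gamma=\gamma^{u,\xi}$ with $(\gamma,a^u\gamma)\in\mathcal P$ and $\E\gamma=\xi$. It is continuous in $(u,\xi)$ with values in $L^2$. Moreover $\bar A\in C^1$, $|D\bar A|\le C$, and
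\begin{equation}\label{e:DA}
D\bar A(u)\xi=\E[a^u\gamma],\qquad\xi\cdot D\bar A(u)\xi=\E[\gamma\cdot a^u\gamma]\ge c_-|\xi|^2.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
(1) Lemma \ref{l:pulse}(3) for $\phi^u-\phi^v$ and \eqref{e:sub} give
$$\E\Big(\fint_{Q_R}|\eta^u-\eta^v|^2\Big)^{1/2}\le C|u-v|+o(1).$$
Apply the mean ergodic theorem to $|\eta^u-\eta^v|^2\wedge K$, and let $K\to\infty$.

(2) Let $\Delta=\dv\nabla$ act on $L^2(\Omega)$ through the spatial shifts. For $\e>0$ put $K_\e=-\Delta(\e-\Delta)^{-1}$ and $v=-(\e-\Delta)^{-1}\dv G$. Since $G$ is curl free, $\nabla v=K_\e G$. Also $\p_tv=\dv K_\e F$. By stationarity,
$$0=\tfrac12\tfrac d{dt}\E v^2=-\E[K_\e G\cdot K_\e F].$$
By spatial ergodicity, $K_\e Y\to Y-\E Y$ in $L^2$ as $\e\to0$. This proves (2).

(3) Let $a,a'$ be random diagonal matrices with entries in $[c_-,c_+]$. Suppose that $(\gamma,a\gamma)$ and $(\gamma',a'\gamma')$ lie in $\mathcal P$, with $\E\gamma=\E\gamma'$. By (2), $\E[(a'\gamma'-a\gamma)\cdot(\gamma'-\gamma)]=0$. Hence
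\begin{equation}\label{e:stab}
c_-\|\gamma'-\gamma\|_{L^2}\le\|(a'-a)\gamma\|_{L^2}.
\end{equation}
This gives uniqueness.

The quotients $\gamma_s=(\eta^{u+s\xi}-\eta^u)/s$ have mean $\xi$ and $L^2$ norm at most $C|\xi|$. Write $(A(\eta^{u+s\xi})-A(\eta^u))/s=a_s\gamma_s$, with $a_s$ as in \eqref{e:lin}. Then $(\gamma_s,a_s\gamma_s)\in\mathcal P$, and $a_s\to a^u$ in probability as $s\to0$. Any weak limit $\gamma$ of $\gamma_s$ therefore has the required properties, and $\E[a^u\gamma]$ is the derivative of $\bar A$ in the direction $\xi$. By uniqueness $\gamma$ is linear in $\xi$, and by \eqref{e:stab} it is continuous in $u$. So $\bar A\in C^1$. The second identity in \eqref{e:DA} follows from (2).
\end{proof}

\subsection{Proof of Theorem \ref{t:hydro}}
We need a lattice form of the Murat--Tartar div-curl lemma (\cite{Ta}). Its proof is in the appendix.

\begin{lem}\label{l:dc}
Let $O=(s,\infty)\times\R^d$. Suppose that $\p_tw_N=\dv F_N$ on $[s_NN^2,\infty)\times\Z^d$, where $s_N\to s$. Suppose also that $[\nabla w_N]_N\rightharpoonup G$ and $[F_N]_N\rightharpoonup F$ weakly in $L^2_\loc(O)$. Then $[F_N\cdot\nabla w_N]_N\to F\cdot G$ as distributions on $O$. If $N^{-1}[w_N]_N$ is bounded in $L^2_\loc(O)$, a subsequence converges in $L^2_\loc(O)$ to some $v$ with $\nabla v=G$ and $\p_tv=\dv F$.
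\end{lem}

\begin{proof}[Proof of Theorem \ref{t:hydro}]
The assertions on $\bar A$ are in Proposition \ref{p:flux}. The difference $v$ of two solutions of \eqref{e:pde} satisfies $|v|\le C\sqrt t$. For compactly supported Lipschitz $\rho(x)$, it also satisfies $\frac d{dt}\int\rho^2v^2\le C\int|\nabla\rho|^2v^2$. Integrating in time, letting $\rho\to e^{-|x|}$ and using Gronwall's lemma proves uniqueness. It remains to prove existence and convergence. Put $O=(0,\infty)\times\R^d$.

\step1 Good sequences.

Let $\phi^\flat$ be the solution with zero initial data. Consider the following countable family of integrable random variables, where $u,\xi\in\Q^d$ and $K\in\mathbb N$:
\begin{itemize}
\item the components of $\eta^u-\eta^0$, $A(\eta^u)-A(\eta^0)$, $\gamma^{u,\xi}$ and $a^u\gamma^{u,\xi}$, with their moduli and squares;
\item the variables $|\gamma^{u,\xi}|^21\{|\gamma^{u,\xi}|+|\eta^u|\ge K\}$.
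\end{itemize}
By the mean ergodic theorem and \eqref{e:conv}, every sequence $N\to\infty$ has a subsequence along which, almost surely,
\begin{equation}\label{e:good}
\int\rho\,[Y]_N\to\E Y\int\rho,\qquad[\nabla\phi^\flat-\eta^0]_N\to0\ \text{ in }L^2_\loc(O),
\end{equation}
for all $Y$ in the family and all $\rho\in C_c(O)$. We call such a subsequence \emph{good}. Fix one, and fix a realization satisfying \eqref{e:good}.

\step2 Identification of the limit.

The difference $\phi_N-\phi^\flat$ solves \eqref{e:lin} with Lipschitz initial data. By \eqref{e:up}, the function $v_N=N^{-1}[\phi_N-\phi^\flat]_N$ satisfies
\begin{equation}\label{e:init}
|v_N(t,x)-h_0(x)|\le C(\sqrt t+1/N).
\end{equation}
By Lemma \ref{l:pulse}(3), $[\nabla\phi_N-\nabla\phi^\flat]_N$ is bounded in $L^2_\loc(O)$. Pass to a further subsequence, and write $F-\bar A(0)$ for the weak limit of $[A(\nabla\phi_N)-A(\nabla\phi^\flat)]_N$. By Lemma \ref{l:dc} we may assume $v_N\to h$ in $L^2_\loc(O)$, where $\p_th=\dv F$.

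For $u\in\Q^d$, \eqref{e:good} gives
$$[\nabla\phi_N-\eta^u]_N\rightharpoonup\nabla h-u,\qquad[A(\nabla\phi_N)-A(\eta^u)]_N\rightharpoonup F-\bar A(u).$$
Apply Lemma \ref{l:dc} to $\phi_N-\phi^u$. For $0\le\rho\in C_c^\infty(O)$ we obtain
$$c_-\limsup_N\int\rho\,\big|[\nabla\phi_N-\eta^u]_N\big|^2\le\int\rho\,(F-\bar A(u))\cdot(\nabla h-u).$$
Hence, at almost every point, $(F-\bar A(u))\cdot(\nabla h-u)\ge0$ for all rational $u$, and so for all $u$. Following Minty, take $u=\nabla h-s\xi$ and let $s\downarrow0$. This gives $F=\bar A(\nabla h)$.

By \eqref{e:init} and uniqueness, $h$ is deterministic, and the convergence holds along the whole good sequence. Along it we have also proved the \emph{local equilibrium} estimate
\begin{equation}\label{e:LE}
\limsup_N\int\rho\,\big|[\nabla\phi_N-\eta^u]_N\big|^2\le C\int\rho\,|\nabla h-u|^2,\qquad u\in\Q^d.
\end{equation}
Finally, \eqref{e:init} and bounded convergence give $\E\int_D|v_N-h|\to0$. Proposition \ref{p:flat}(2) gives $\E\int_DN^{-1}|[\phi^\flat]_N|\to0$.
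\end{proof}

\section{Proof of the fluctuation results}
A single large jump has a nonlinear effect near the point where it occurs. We first show that its macroscopic effect is nevertheless linear and deterministic. Lemma \ref{l:ES} then handles all the jumps at once.

\subsection{The response to one large jump}
The next statement is deterministic. Let $\phi_N$ be any solutions on $[0,\infty)$, and let $b_N>0$. Here $N\to\infty$ need not be an integer. Let $w_N$ be the response to changing one block, or to inserting one jump, at $(s_N,y_N)$. Assume that $(s_N/N^2,y_N/N)\to(s,y)$, that the pulse $w_N$ has size $O(b_N)$, and that its total mass is $z_Nb_N$ with $z_N\to z$. Put
$$\lambda_N=b_NN^{-d-1},\qquad W_N=w_N/\lambda_N,\qquad q_N=N^{-1}[W_N]_N=N^db_N^{-1}[w_N]_N.$$

\begin{prop}\label{p:resp}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\lambda_N\to0$, the relations \eqref{e:good} and \eqref{e:LE} hold, and $\bar a=D\bar A(\nabla h)$.
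\item[(b)] $\lambda_N\to\infty$, \eqref{e:kappa} holds, and $\bar a=\kappa$.
\item[(c)] $\lambda_N=1$, \eqref{e:kappa} holds, $\bar a=\kappa$, and $|[\nabla_i\phi_N]_N|\to\infty$ locally in measure for each $i$.
\end{enumerate}
Then $\int q_N(t,x)f(x)\,dx\to z\,g_{t,f}(s,y)$ for $t>s$ and $f\in C_c^\infty(\R^d)$. In case {\rm(b)}, moreover, $[\nabla W_N]_N\to z\nabla\Gamma(\cdot,\cdot\,;s,y)$ strongly in $L^2_\loc((s,\infty)\times\R^d)$.
\end{prop}
\begin{proof}
Let $O=(s,\infty)\times\R^d$. For times after $s_N+1$ we have $\p_tW_N=\dv(a_N\nabla W_N)$, where
$$(a_N)_i=\int_0^1A_i'(\nabla_i\phi_N+r\lambda_N\nabla_iW_N)\,dr.$$
By Lemma \ref{l:pulse}(2), $[\nabla W_N]_N$ is bounded in $L^2([s',T]\times\R^d)$ whenever $s<s'<T$. By \eqref{e:pulse} and Lemma \ref{l:dc}, along a subsequence $q_N\to q$ in $L^2_\loc(O)$ and $[a_N\nabla W_N]_N\rightharpoonup F$. The limit satisfies $\p_tq=\dv F$ and
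\begin{equation}\label{e:q}
|q(t,x)|\le C(t-s)^{-d/2}e^{-c|x-y|/\sqrt{t-s}},\qquad\int q(t,x)\,dx=z.
\end{equation}

\step1 $F=\bar a\nabla q$ in case (a).

Let $u,\xi\in\Q^d$ and $\gamma=\gamma^{u,\xi}$. Choose $\psi(0,\cdot)$ with gradient $\gamma(0,\cdot)$, and put $\psi(t)=\psi(0)+\int_0^t\dv(a^u\gamma)$. Then $\nabla\psi=\gamma$ for a.e.\ $t$, outside a fixed null set of realizations which we discard. Pointwise,
$$(a_N\nabla W_N-a^u\gamma)\cdot(\nabla W_N-\gamma)\ge-C|(a_N-a^u)\gamma|^2.$$
Since the $A_i'$ are bounded and continuous, for each $K\in\mathbb N$ there is $C_K$, independent of $u$ and $\xi$, with
$$|(a_N-a^u)\gamma|^2\le C|\gamma|^21\{|\gamma|+|\eta^u|\ge K\}+\frac1K+C_K\big(|\nabla\phi_N-\eta^u|^2+\lambda_N^2|\nabla W_N|^2\big).$$
Apply Lemma \ref{l:dc} to $W_N-\psi$, and use \eqref{e:DA}, \eqref{e:good} and \eqref{e:LE}. After enlarging $C_K$, we find that almost everywhere, for all such $u,\xi,K$,
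$$(F-D\bar A(u)\xi)\cdot(\nabla q-\xi)\ge-C\,\E\big[|\gamma|^2;\,|\gamma|+|\eta^u|\ge K\big]-\frac CK-C_K|\nabla h-u|^2.$$
At a fixed point let $u\to\nabla h$, using the continuity in Proposition \ref{p:flux}. Then let $K\to\infty$. This gives $(F-\bar a\xi)\cdot(\nabla q-\xi)\ge0$ for all $\xi$, whence $F=\bar a\nabla q$.

\step2 $F=\kappa\nabla q$ in cases (b) and (c).

In case (b), \eqref{e:kappa} gives, for each $\delta>0$,
$$|(a_N-\kappa)\nabla W_N|\le\delta|\nabla W_N|+C_\delta/\lambda_N.$$
So $[(a_N-\kappa)\nabla W_N]_N\to0$ in $L^2_\loc(O)$, and $F=\kappa\nabla q$. Lemma \ref{l:dc} then shows that $[\nabla W_N\cdot\kappa\nabla W_N]_N\to\nabla q\cdot\kappa\nabla q$. Together with weak convergence, this gives strong convergence of the gradients.

In case (c), $[a_N]_N\to\kappa$ locally in measure, because $[\nabla W_N]_N$ is bounded in $L^2_\loc(O)$. Again $F=\kappa\nabla q$.

\step3 Conclusion.

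We now have $q(t,x)=\int\Gamma(t,x;s',y')q(s',y')\,dy'$ for $s<s'<t$. Let $s'\downarrow s$. By \eqref{e:q} and the continuity of $\Gamma$, we get $q=z\Gamma(\cdot,\cdot\,;s,y)$. So the whole sequence converges. By the equation, the functions $t\mapsto\int q_N(t,x)f(x)\,dx$ have derivatives bounded in $L^2_\loc(s,\infty)$. They therefore converge at every $t>s$.
\end{proof}

\subsection{The slopes at the critical index}
The following lemma verifies the hypothesis of case (c).

\begin{lem}\label{l:crit}
Assume \eqref{e:kappa} and $\E|Z(1)|^{\alpha_c}=\infty$. Fix $L$, and let $(T,X)$ be independent of the noise and uniform on $D_N=[0,LN^2]\times\{|x|_\infty\le LN\}$. Then $|\nabla_i\phi_N(T,X)|\to\infty$ in probability for each $i$.
\end{lem}
\begin{proof}
Fix $K$ and $n$, and let $\delta=n^{-2}$. There are $c_\delta\in(0,1)$ and $M_\delta\ge1$ with the following property. If $M,R\ge M_\delta$ and $|z|=MR^{d+1}$, then the response $w$ of any solution to a jump $z$ at $(0,0)$ satisfies
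\begin{equation}\label{e:two}
c_\delta M\le|\nabla_iw|\le M/c_\delta\quad\text{outside a fraction $\delta$ of }Q_R'.
\end{equation}
Indeed, consider any sequence with $M,R\to\infty$ and $z$ of constant sign. Proposition \ref{p:resp}(b), with $N=R$ and $b_N=|z|$, shows that $M^{-1}[\nabla_iw]_R\to\pm\p_i\Gamma$ in $L^2_\loc$. Here $\Gamma$ is a Gaussian kernel, so $\p_i\Gamma$ is locally bounded and nonzero almost everywhere.

Choose $M_\delta\le M_1<\dots<M_n$ with $c_\delta M_{j+1}-M_j/c_\delta>2K$. Define $S_j=S_{M_j}(T,X)$ by \eqref{e:S}, with $r_0=M_jM_\delta^{d+1}$ and with $r_1$ so large that $\pi(S_j)\ge\delta^{-2}$. These parameters do not depend on $N$. So $S_j$ lies in positive times with probability $1-o(1)$.

Let $F_0=\nabla_i\phi_N(T,X)$. Let $F_j$ be the same quantity after inserting one jump $(T-s,X-y,z)$ from $S_j$. By Lemma \ref{l:ins},
$$\PP(|F_j|\le K)\ge\PP(|F_0|\le K)-\delta-o(1).$$
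Given $(s,y,z)$, the law of $(T-s,X-y)$ is within $o(1)$ of the uniform law on $D_N$ in total variation. Hence, up to $o(1)$, the position of the jump is independent of $(s,y,z)$. Applying \eqref{e:two} at that position shows that, with probability at least $1-n\delta-o(1)$,
$$c_\delta M_j\le|F_j-F_0|\le M_j/c_\delta\qquad\text{for all }1\le j\le n.$$
On this event at most one of $F_1,\dots,F_n$ lies in $[-K,K]$. Summing over $j$ gives
$$\limsup_N\PP(|F_0|\le K)\le1/n+n\delta+\delta\le3/n.$$
Since $n$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:fluct}}
\begin{proof}
Let $b_N=N^{(d+2)/\alpha}$, so that $N^db_N^{-1}=N^{-\chi}$ and $\lambda_N=N^{\chi-1}$. Two standard consequences of \eqref{e:tail} are
\begin{equation}\label{e:dom}
\PP(\|\zeta_k\|>r)\le Cr^{-\alpha},\qquad-\log\E e^{i\theta Z(1)}=\Psi_\alpha(\theta)+o(|\theta|^\alpha)\quad(\theta\to0).
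\end{equation}
It suffices to prove convergence along a subsequence of any given sequence. We may therefore assume that, almost surely, the hypotheses on $\phi_N$ in one case of Proposition \ref{p:resp} hold. For $\alpha>\alpha_c$ this is case (a), along a good sequence. For $\alpha<\alpha_c$ it is case (b). For $\alpha=\alpha_c$ it is case (c), by Lemma \ref{l:crit}.

\step1 The linear approximation.

Fix $t$ and $f$, and put $g=g_{t,f}$. This function is continuous for $s<t$, and $|g(s,y)|\le Ce^{-|y|}$. Let $Y_N$ be the random variable in the theorem, and let
$$L_N=b_N^{-1}\sum_{k=(n,y),\ 0\le n<N^2t}g(n/N^2,y/N)\,\zeta_k(1).$$
By \eqref{e:dom} and convergence of Riemann sums, $\log\E e^{iL_N}\to-\int\Psi_\alpha(g)$. The same computation applies to linear combinations over finitely many $(t,f)$. It remains to show that $U_N=Y_N-L_N$ tends to zero in probability.

\step2 $\E\Phi(U_N)\to0$.

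The variable $U_N$ is integrable and centered. Let $\Delta_k$ be its change when $\zeta_k$ is replaced by an independent copy $\zeta_k'$. With $q_N$ the rescaled response, we have
$$\Delta_k=\int q_N(t,x)f(x)\,dx-g(n/N^2,y/N)\,b_N^{-1}\big(\zeta_k'(1)-\zeta_k(1)\big).$$
Put $m_k=\|\zeta_k\|\vee\|\zeta_k'\|$. Lemma \ref{l:pulse}(1) gives
\begin{equation}\label{e:Dk}
|\Delta_k|\le Cb_N^{-1}m_k\,e^{-c|y|/N}.
\end{equation}
Fix a large $M$. We split $\sum_k\E\Phi(\Delta_k)$ according to the size of $m_k$. By \eqref{e:dom}, \eqref{e:Dk} and $b_N^\alpha=N^{d+2}$,
$$\sum_k\E\big[\Delta_k^2;\,m_k\le b_N/M\big]\le CM^{\alpha-2},\qquad\sum_k\E\big[|\Delta_k|;\,m_k>Mb_N\big]\le CM^{1-\alpha}.$$
Exchanging $\zeta_k$ and $\zeta_k'$ changes the sign of $\Delta_k$. So the remaining part is at most $CM^\alpha N^{-d-2}\sum_ke_N(k)$, where
$$e_N(k)=\E\big[|\Delta_k|\,1\{\|\zeta_k\|\le Mb_N\}\ \big|\ b_N/M<\|\zeta_k'\|\le Mb_N\big].$$
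(If the conditioning event is null, put $e_N(k)=0$.) By \eqref{e:Dk}, $e_N(k)\le CMe^{-c|y|/N}$.

Fix $(s,y)\in(0,t)\times\R^d$, and let $k_N=(\lfloor N^2s\rfloor,\lfloor Ny\rfloor)$. The conditioning involves only $\zeta'_{k_N}$, which is independent of the noise. For almost every noise, Proposition \ref{p:resp} applies to \emph{every} sequence of changes of $\zeta_{k_N}$ of size $O(b_N)$. The masses $z_N$ are bounded, so we may pass to subsequences along which they converge. We conclude that $|\Delta_{k_N}|1\{\|\zeta_{k_N}\|\le Mb_N\}\to0$. By bounded convergence $e_N(k_N)\to0$, and by dominated convergence $N^{-d-2}\sum_ke_N(k)\to0$.

Lemma \ref{l:ES} now gives $\limsup_N\E\Phi(U_N)\le C(M^{\alpha-2}+M^{1-\alpha})$. Let $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:eq}}
\begin{proof}
The Gaussian kernel satisfies
$$|g(s,y)|\le C(1+s)^{-(d+1)/2}e^{-c|y|/\sqrt{1+s}},$$
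so $g\in L^\alpha$ because $\alpha>\alpha_c$. Fix an integer $T\ge1$. The variable in the theorem has the law of
$$Y_N=\lambda_N^{-1}\int[\eta^u-u]_N(T,x)\cdot f(x)\,dx.$$
Define $L_N$ as before, using the blocks with $0\le n<N^2T$ and the weight $g(T-s,y)$. Then $L_N\Rightarrow\int_0^T\!\int g\,d\Lambda$.

We apply Lemma \ref{l:ES} to $Y_N-L_N$. Resampling the block $(n,y)$ leaves $\eta^u(n,\cdot)$ unchanged. It therefore changes $\eta^u$ by the gradient of a pulse.

Consider first the blocks with $n\ge0$. The solution $\phi^u$ satisfies \eqref{e:LE} with $h=u\cdot x$ along good sequences. To see this, add $|\eta^u-\eta^v|^2$, $v\in\Q^d$, to the family in \eqref{e:good}, and use Proposition \ref{p:flux}(1). After summation by parts, the change of $Y_N$ is $-\int q_N(T,x)(\dv f+O(1/N))\,dx$. So Step 2 of the preceding proof shows that these blocks contribute $o(1)$.

Now consider the blocks with $n<0$. Let $w$ be the response of the stationary solution to resampling the block $(0,0)$, a pulse of size $m$. By Jensen's inequality and space-time stationarity, these blocks contribute at most
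$$C\sum_{j>TN^2}\E\sum_x\Phi\big(\lambda_N^{-1}|\nabla w(j,x)|\big).$$
For $t\ge1$, $\nabla w$ solves a linear equation whose generator is bounded on $\ell^1$ and $\ell^2$. Its norms at time $j$ are thus bounded by a constant times those at any time in $[j-1,j]$. By \eqref{e:dom}, $\E\min(m/\beta,m^2/\beta^2)\le C\beta^{-\alpha}$. Summing over $R=2^l\sqrt TN$, $l\ge0$, and using Lemma \ref{l:pulse}(2), we bound the contribution by
$$C\sum_R\E\min\Big(\frac{mR}{\lambda_N},\frac{m^2R^{-d}}{\lambda_N^2}\Big)\le C\sum_RR^{d+2}(\lambda_NR^{d+1})^{-\alpha}\le C\,T^{(d+1)(\alpha_c-\alpha)/2}.$$
Here $C$ does not depend on $T$ or $N$. Letting $N\to\infty$ and then $T\to\infty$ completes the proof.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{l:dc}]
Put $v_N=N^{-1}[w_N]_N$ and $\hat F_N=[F_N]_N$. Let $\nabla^N$ and $\dv^N$ be the difference quotients of step $1/N$ on $\R^d$. Then $\nabla^Nv_N=[\nabla w_N]_N$ and $\p_tv_N=\dv^N\hat F_N$.

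\step1 Compactness.

Work on a bounded cylinder $D$ with closure in $O$. Let $j_\delta$ be a spatial mollifier of range $\delta$. The function $v_N$ is constant on cubes of side $1/N$, and $\nabla^Nv_N$ is bounded in $L^2_\loc$. Hence
$$\|v_N-j_\delta*v_N\|_{L^2(D)}\le C(\delta+1/N).$$
For fixed $\delta$, the space and time derivatives of $j_\delta*v_N$ are bounded in $L^2(D)$. By the Poincar\'e inequality and Rellich's theorem, $v_N-\fint_Dv_N$ is precompact in $L^2(D)$. Every limit $v$ satisfies $\nabla v=G$ and $\p_tv=\dv F$. Exhausting $O$ by cylinders proves the last assertion of the lemma.

\step2 The product.

Subtract $\fint_Dv_N$ from $v_N$, and pass to a subsequence with $v_N\to v$ in $L^2(D)$. For $\rho\in C_c^\infty(D)$, multiply the equation by $\rho v_N$ and sum by parts:
$$\int\rho\,\hat F_N\cdot\nabla^Nv_N=\frac12\int v_N^2\,\p_t\rho-\sum_i\int(\hat F_N)_i\,v_N(t,x+e_i/N)\,\nabla_i^N\rho.$$
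The right side converges to $\frac12\int v^2\p_t\rho-\int vF\cdot\nabla\rho$. This equals $\int\rho F\cdot G$, as one sees by mollifying $\p_tv=\dv F$ and testing with $\rho$ times the mollified $v$. The limit does not depend on the subsequence.
\end{proof}

\end{document}
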